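\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\Cl}{\mathcal C}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Energy estimates for the free field on cable graphs with applications to the one-arm exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical one-arm exponent of the cable Gaussian free field on every graph with controlled weights, volume growth $r^\alpha$ and Green function decay $r^{-\nu}$. A sign cluster reaches distance $R$ with probability of order $R^{-\nu/2}$ if $\nu<2\alpha/3$, and of order $R^{-(\alpha-\nu)}$ if $\nu>2\alpha/3$. When $\nu=2\alpha/3$ our bounds match up to a factor $\log R$. We also obtain the cluster volume exponent and the boundary exponent of a half-space. The main tool is Caccioppoli's inequality, applied to a conditional expectation of the field.
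\end{abstract}

\section{Introduction}

\subsection{The problem and its background}

Replace each edge of a transient graph by an interval, and consider the Gaussian free field $\varphi$ on the resulting cable space. The connected components of $\{\varphi\neq0\}$ form a percolation model with long-range dependence. It was introduced by Lupu \cite{Lupu}, who identified these components with the clusters of a Brownian loop soup. On the graphs considered here the model is critical. Write $\Cl(x)$ for the set of vertices in the component of a vertex $x$. This article is about the \emph{one-arm probability}
$$\theta(x,R)=\PP\big(\Cl(x)\not\subset B(x,R)\big).$$

We work in the setting of Drewitz, Pr\'evost and Rodriguez \cite{DPR1}. Balls of radius $r$ have volume of order $r^\alpha$, and the Green function at distance $r$ is of order $r^{-\nu}$. For $\mathbb Z^d$ we have $\alpha=d$ and $\nu=d-2$. The class also contains the transient groups of polynomial growth and many fractal graphs. The picture suggested by \cite{Werner,DPR1} is that $\theta$ decays like $R^{-\nu/2}$ below an upper critical dimension and has mean-field behavior above it. The dividing line should be $\nu=2\alpha/3$, which is $d=6$ for the lattice.

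The first bounds on $\mathbb Z^d$ are due to Ding and Wirth \cite{DW}. On general graphs, the lower bound $cR^{-\nu/2}$ is proved in \cite{DPR1}, with a matching upper bound when $\nu<1$. The same authors obtained $R^{-\nu/2+o(1)}$ for $\nu\le\alpha/2$ in \cite{DPR2}, and the exact order for $\nu<\alpha/2$ in \cite{DPR3}. For $\mathbb Z^d$ with unit weights, Cai and Ding found the order $R^{-2}$ when $d>6$ \cite{CD1}. They then found the order $R^{-(d-2)/2}$ when $3\le d\le5$, and $R^{-2+o(1)}$ when $d=6$ \cite{CD2}. To our knowledge, the exponent on general graphs has remained open for $\nu>\alpha/2$.

We settle this problem for all values of $\alpha$ and $\nu$. Theorem \ref{th-main} states that, uniformly in $x$ and $R\ge1$,
\begin{equation}\label{eq-intro}
\theta(x,R)\asymp\begin{cases}R^{-\nu/2}&\text{if }\nu<2\alpha/3,\\ R^{-(\alpha-\nu)}&\text{if }\nu>2\alpha/3.\end{cases}
\end{equation}
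On the dividing line, $\theta(x,R)$ lies between $cR^{-\nu/2}$ and $CR^{-\nu/2}(1+\log R)$. The proof uses none of the one-arm estimates quoted above, and the graph need not have any symmetry.

\subsection{The energy technique}

Fix a finite set $U$ and reveal the \emph{negative} clusters that touch its boundary. Let $M$ be the conditional expectation of $\varphi$ given this information. Then $M$ is negative on the revealed clusters, and it is non-negative and harmonic elsewhere. Its positive part $H$ is therefore subharmonic. Because $M$ has mean zero, $\EE H(x)$ controls the probability that $x$ is connected to the boundary. Exploring negative clusters in this way is the starting point of \cite{CD2}. Related exploration arguments appear in \cite{LW,DW}.

We estimate $H$ in $L^2$. Let $N$ be the field $\varphi$ restricted to the clusters of both signs that touch the boundary. Conditioning twice gives
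$$\EE[H(x)^2]=\EE[H(x)N(x)].$$
Sum this identity against a cut-off function. The right-hand side is then controlled by the Dirichlet energy of $H$ and the Green energy of $N$. Caccioppoli's inequality bounds the first in terms of $\EE[H^2]$. The second is small when the one-arm probability is small, since $N$ then vanishes at most vertices. The outcome is an inequality of the form $m^2\le Am^\gamma+B$, with $\gamma\le1$, for the size $m$ of $H$. Solving it gives the upper bounds in \eqref{eq-intro}.

\subsection{The lattice with arbitrary conductances}\label{sec-model}

Assign to each edge of $\mathbb Z^d$, $d\ge3$, a conductance in $[1,2]$, in a completely arbitrary way. The following statements are special cases of our results. The constants depend only on $d$.
\begin{enumerate}
\item If $d=3,4,5$, then $\theta(x,R)\asymp R^{-(d-2)/2}$ and $\PP(|\Cl(x)|\ge n)\asymp n^{-(d-2)/(d+2)}$.
\item If $d\ge7$, then $\theta(x,R)\asymp R^{-2}$ and $\PP(|\Cl(x)|\ge n)\asymp n^{-1/2}$.
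\item If $d=6$, then $cR^{-2}\le\theta(x,R)\le CR^{-2}(1+\log R)$.
\item Take all conductances equal to $1$, and let the field vanish outside a half-space. From a vertex next to the boundary, the one-arm probability is of order $R^{-d/2}$ if $d=3,4,5$, and of order $R^{-3}$ if $d\ge7$.
\end{enumerate}
The one-arm estimates in items 1 and 2 were known for $d=3$ \cite{DPR3} and for constant conductances \cite{CD1,CD2}. For the volume tails in those cases, see \cite{CD1,CD3,DPR4}.

\subsection{Outline}

Section \ref{sec-graph} lists the assumptions on the graph and proves the deterministic estimates. Section \ref{sec-field} recalls the Markov property of the field and introduces $H$ and $N$. The central argument is in Section \ref{sec-upper}, which ends with the upper bound, Theorem \ref{th-upper}. Section \ref{sec-lower} adds the lower bounds and the volume estimates. Section \ref{sec-Dir} treats fields with a Dirichlet boundary condition, and Section \ref{sec-ex} contains examples.

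\section{Weighted graphs and Green functions}\label{sec-graph}

\subsection{Standing assumptions}

Let $X$ be the vertex set of an infinite, connected, locally finite graph. Each edge carries a weight $\mu_{xy}=\mu_{yx}>0$, and $\mu_{xy}=0$ when $x,y$ are not neighbors. Set
$$\pi(x)=\sum_y\mu_{xy},\qquad P(x,y)=\frac{\mu_{xy}}{\pi(x)},\qquad G(x,y)=\sum_{n\ge0}\frac{P^n(x,y)}{\pi(y)}.$$
The Markov chain with kernel $P$ is denoted by $(Z_n)$, and its law by $\mathbf P_x$. Let $d$ be a metric on $X$, for instance the graph distance, and let $B(x,r)$ be the closed ball. We fix $0<\nu<\alpha$ and make three assumptions throughout.
\begin{description}
\item[Assumption A1 (weights)] $P(x,y)\ge c$ whenever $x,y$ are neighbors.
\item[Assumption A2 (volume)] $cr^\alpha\le\pi(B(x,r))\le Cr^\alpha$ for all $x$ and all $r\ge1$.
\item[Assumption A3 (Green function)] For all $x,y$,
$$c(1+d(x,y))^{-\nu}\le G(x,y)\le C(1+d(x,y))^{-\nu}.$$
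\end{description}
From now on, $c$ and $C$ denote positive constants that depend only on $\alpha$, $\nu$ and the constants in A1--A3. The same goes for the constants implicit in $\asymp$. We set
$$\beta=\alpha-\nu,\qquad \rho=\min\{\nu/2,\beta\}.$$
Thus $\rho=\nu/2$ exactly when $\nu\le2\alpha/3$.

We have $1/G(x,x)\le\pi(x)\le\pi(B(x,1))$. Hence $\pi\asymp1$, and the cardinality of $B(x,r)$ is of order $r^\alpha$. The degrees are bounded by A1. Neighbors satisfy $G(x,y)\ge P(x,y)/\pi(y)\ge c$, so they are at distance at most some constant $\ell\ge1$.

A \emph{dyadic number} is one of $1,2,4,\dots$.

\begin{lem}\label{lem-sums}
For all $x,z\in X$ and $r\ge1$,
\begin{align}
\sum_{y\in B(x,r)}G(z,y)&\le Cr^\beta,\label{eq-sum}\\
\sum_{y,w\in B(x,r)}G(x,y)G(y,w)G(w,x)&\le C\sum_{s\le2r,\ s\ \mathrm{dyadic}}s^{2\alpha-3\nu}.\label{eq-tri}
\end{align}
\end{lem}
\begin{proof}
Summing over dyadic shells gives $\sum_{y\in B(z,r)}G(z,y)\le Cr^\beta$. Each remaining term in \eqref{eq-sum} is at most $Cr^{-\nu}$, and there are at most $Cr^\alpha$ of them.

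In \eqref{eq-tri} we may assume by symmetry that $d(x,w)\le d(x,y)$. Group the terms according to the least dyadic $s\ge d(x,y)$. Then $G(x,y)\le Cs^{-\nu}$ and $y,w\in B(x,s)$. Two applications of \eqref{eq-sum} bound the group by $Cs^{2\beta-\nu}=Cs^{2\alpha-3\nu}$.
\end{proof}

\subsection{Cut-off functions and subharmonic functions}

The Dirichlet form is
$$\mathcal E(f,g)=\frac12\sum_{x,y}\mu_{xy}(f(x)-f(y))(g(x)-g(y)).$$
It equals $\sum_x\pi(x)f(x)(g-Pg)(x)$ when $f$ has finite support. If $f$ and $g$ both have finite support, then
\begin{equation}\label{eq-dual}
\Big(\sum_xf(x)g(x)\Big)^2\le\mathcal E(f,f)\sum_{x,y}g(x)G(x,y)g(y).
\end{equation}
Indeed, on a finite set containing both supports, the killed Green function is the inverse of the matrix of $\mathcal E$. Apply the Cauchy--Schwarz inequality and let the set increase to $X$.

\begin{lem}[Cut-off functions]\label{lem-cut}
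There is a constant $\kappa\ge1$ with the following property. For each $o\in X$ and $r\ge1$, some function $\eta:X\to[0,1]$ equals $1$ on $B(o,r)$, vanishes outside $B(o,\kappa r)$, and satisfies $\mathcal E(\eta,\eta)\le Cr^\nu$.
\end{lem}
\begin{proof}
Let $g=G(o,\cdot)$ and choose $a\asymp r^{-\nu}$ so that $g\ge2a$ on $B(o,r)$. Put $\eta=\min\{1,(g-a)_+/a\}$. The statement about the support follows from A3. Since $\eta$ is a non-decreasing $a^{-1}$-Lipschitz function of $g$,
$$\mathcal E(\eta,\eta)\le a^{-1}\mathcal E(\eta,g)=a^{-1}\eta(o)=a^{-1}.\qedhere$$
\end{proof}

A function $h$ is \emph{subharmonic} on a set if $Ph\ge h$ on that set.

\begin{lem}[Caccioppoli's inequality]\label{lem-Cacc}
If $\eta$ has finite support and $h\ge0$ is subharmonic on this support, then
$$\mathcal E(\eta h,\eta h)\le\frac12\sum_{x,y}\mu_{xy}h(x)h(y)(\eta(x)-\eta(y))^2.$$
\end{lem}
\begin{proof}
The left-hand side minus the right-hand side equals $\mathcal E(\eta^2h,h)$. This is the identity behind the Doob transform, and it can be checked edge by edge. Subharmonicity gives $\mathcal E(\eta^2h,h)\le0$.
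\end{proof}

We need only a weak form of the mean value inequality. We include its proof because $d$ is not assumed to be the graph distance.

\begin{lem}\label{lem-MV}
For each $\epsilon\in(0,1)$ there is $C_\epsilon$ such that, if $r\ge1$ and $v\ge0$ is subharmonic on $B(o,r)$, then
$$v(o)\le\epsilon\max_{B(o,r+\ell)}v+C_\epsilon r^{-\alpha}\sum_{y\in B(o,r)}v(y).$$
\end{lem}
\begin{proof}
Let $\tau(x,s)$ be the exit time from $B(x,s)$, where $s\ge1$. By \eqref{eq-sum}, $\mathbf E_z\tau(x,s)\le Cs^\beta$ for all $z$. Let $b$ be a small constant and suppose $s\ge1/b$. For $y\in B(x,bs)$, the Green function killed outside $B(x,s)$, evaluated at $(x,y)$, is at least
$$G(x,y)-\sup_{w\notin B(x,s)}G(w,y)\ge c(bs)^{-\nu}-Cs^{-\nu}\ge s^{-\nu}.$$
Hence $\mathbf E_x\tau(x,s)\ge cs^\beta$. This also holds for $s<1/b$, because $\tau(x,s)\ge1$. The Markov property gives $\mathbf E_x\tau(x,s)\le t+Cs^\beta\mathbf P_x(\tau(x,s)>t)$ for all $t>0$. So there is $c_1\in(0,1)$ such that
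$$\mathbf P_x(\tau(x,s)>c_1s^\beta)\ge c_1\qquad(x\in X,\ s\ge1).$$

The lemma is trivial for $r$ bounded in terms of $\epsilon$, so let $r$ be large. Choose $k$ with $(1-c_1)^k\le\epsilon/2$. Put $s=r/k-\ell$ and $t=\lfloor c_1s^\beta\rfloor$, so that $t\ge c_\epsilon r^\beta$. Before time $\tau=\tau(o,r)$, the walk started at $o$ makes $k$ successive exits from balls of radius $s$, each centered at the previous exit point. Therefore $\mathbf P_o(\tau\le t)\le\epsilon/2$. Average the inequality $v(o)\le\mathbf E_ov(Z_{n\wedge\tau})$ over $0\le n<t$ to get
$$v(o)\le\frac\epsilon2\max_{B(o,r+\ell)}v+\frac1t\sum_{y\in B(o,r)}G(o,y)\pi(y)v(y).$$
By \eqref{eq-sum}, the terms with $y\in B(o,b'r)$ contribute at most $(\epsilon/2)\max_{B(o,r)}v$ if $b'=b'(\epsilon)$ is small. In the other terms, $G(o,y)\pi(y)/t\le C_\epsilon r^{-\nu-\beta}=C_\epsilon r^{-\alpha}$.
\end{proof}

\section{The free field on the cable space}\label{sec-field}

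\subsection{Positive association and the Markov property}

The cable space $\mathbf X$ is obtained by replacing each edge $\{x,y\}$ by an interval of length $1/\mu_{xy}$. Brownian motion $(\xi_t)$ on $\mathbf X$, observed at its visits to successive distinct vertices, is the chain $(Z_n)$. The free field $\varphi$ is the continuous centered Gaussian process on $\mathbf X$ defined as follows. Its values at the vertices have covariance $G$, and they are joined along the edges by independent standard Brownian bridges. See \cite{Lupu,DPR1}. Almost surely, $\varphi$ vanishes at no vertex.

We use two standard properties. The first is that increasing events are positively correlated, since the covariance is non-negative \cite{Pitt}. Connection by a path on which $\varphi>0$ is an increasing event. So is $\{\varphi(x)\ge1\}$, and this event has probability at least $c$. Together with the symmetry $\varphi\mapsto-\varphi$, this gives, for $U\subset X$ and vertices $x,y,z$,
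\begin{align}
\PP(\Cl(x)\not\subset U)&\le C\,\EE\big[|\varphi(x)|;\ \Cl(x)\not\subset U\big],\label{eq-FKG1}\\
\PP(y,z\in\Cl(x))&\le C\,\EE\big[\varphi(y)\varphi(z);\ y,z\in\Cl(x)\big].\label{eq-FKG2}
\end{align}

The second is the \emph{strong Markov property} \cite{Lupu,Szn}. Let $\K\subset\mathbf X$ be a random compact set with finitely many components. Assume that, for each open set $O$, the event $\{\K\subset O\}$ is determined by $\varphi|_O$. Let $\F_\K$ be the $\sigma$-field generated by $\K$ and $\varphi|_\K$, and let $T_\K$ be the hitting time of $\K$. Then, given $\F_\K$, the field is Gaussian with mean
$$z\mapsto\mathbf E_z[\varphi(\xi_{T_\K});\ T_\K<\infty]$$
and covariance $G_\K$, the Green function of Brownian motion killed on $\K$.

\begin{lem}\label{lem-green}
Let $\K\subset\mathbf X$ be a compact set, each component of which contains a vertex. Let $S\subset X$ contain the vertices of $\K$ and their neighbors, and let $T_S$ be the hitting time of $S$ by $(Z_n)$. For all $x,y\in X$,
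$$0\le G(x,y)-G_\K(x,y)\le\sum_{w\in S}\mathbf P_x(T_S<\infty,\ Z_{T_S}=w)\,G(w,y).$$
The probability in this sum is at most $CG(x,w)$.
\end{lem}
\begin{proof}
An edge that meets $\K$ has an endpoint in $\K$, so both its endpoints are in $S$. Brownian motion started at a vertex thus hits $S$ no later than $\K$. This gives $G_S\le G_\K\le G$, and the sum in the statement equals $G(x,y)-G_S(x,y)$. Finally, the walk from $x$ visits $w$ with probability $G(x,w)/G(w,w)$.
\end{proof}

\subsection{Exploring from the boundary}

Let $U\subset X$ be finite and non-empty. Let $\partial U$ be the set of vertices outside $U$ with a neighbor in $U$. Let $\mathbf U$ be the union of the closed edges that have an endpoint in $U$.

\begin{defin}\label{def-HN}
Let $\K$ be the union of $\partial U$ and the closures of the components of $\mathbf U\cap\{\varphi\ne0\}$ that meet $\partial U$. Define $\K^-$ in the same way, using $\mathbf U\cap\{\varphi<0\}$. For $x,y\in U\cup\partial U$, set
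$$H(x)=\mathbf E_x\big[\varphi_+(\xi_{T_{\K^-}})\big],\qquad N(x)=\varphi(x)\mathbf 1_{\{x\in\K\}},$$
$$v(x)=\EE[H(x)^2],\qquad\Gamma(x,y)=\EE[N(x)N(y)].$$
\end{defin}

The strong Markov property applies to both $\K$ and $\K^-$. Almost surely, a vertex $x\in U$ belongs to $\K$ if and only if $\Cl(x)\not\subset U$.

\begin{lem}\label{lem-HN}
The following properties hold for all $x,y\in U$.
\begin{enumerate}
\item $N(x)=\EE[\varphi(x)\mid\F_\K]$ and $\Gamma(x,y)=G(x,y)-\EE G_\K(x,y)\ge0$.
\item $H$ and $v$ are subharmonic on $U$.
\item $\EE|N(x)|=2\,\EE H(x)\le2\sqrt{v(x)}$.
\item $v(x)=\EE[H(x)N(x)]$ and $v(x)\le G(x,x)$.
\end{enumerate}
\end{lem}
\begin{proof}
Brownian motion started in $U$ stays in $\mathbf U$ until it hits $\partial U$. If $\varphi\ne0$ at a point of $\K$, then $\K$ contains a neighborhood of that point in $\mathbf U$. So the motion started at $x\in U\setminus\K$ first meets $\K$ at a zero of $\varphi$. The Markov property now gives the conditional mean in (1), as well as
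$$\EE[\varphi(x)\varphi(y)\mid\F_\K]=N(x)N(y)+G_\K(x,y).$$
Taking expectations proves (1).

Observe that $\varphi_+=0$ on $\K^-\setminus\partial U$. If $x\in U\cap\K^-$, then $H(x)=0\le PH(x)$. If $x\in U\setminus\K^-$, let $\sigma$ be the first time that the motion reaches a neighbor of $x$. On $\{T_{\K^-}<\sigma\}$ it meets $\K^-$ inside an edge, where $\varphi_+=0$. Hence
$$H(x)=\mathbf E_x[H(\xi_\sigma);\ T_{\K^-}\ge\sigma]\le PH(x).$$
Jensen's inequality gives $H^2\le P(H^2)$ on $U$, and (2) follows.

Let $M(x)=\EE[\varphi(x)\mid\F_{\K^-}]$. As in the first paragraph, the motion started at $x\in U\setminus\K^-$ first meets $\K^-$ at a point where $\varphi\ge0$. Consequently
$$M(x)=H(x)-|\varphi(x)|\mathbf 1_{\{x\in\K^-\}},\qquad H(x)=M(x)_+.$$
Since $\EE M(x)=0$, we get $\EE H(x)=\EE[|\varphi(x)|;\ x\in\K^-]$. By symmetry this is $\frac12\EE|N(x)|$, which proves (3).

Finally, $H(x)$ is measurable with respect to $\F_{\K^-}$. It is also measurable with respect to $\F_\K$, since $\K$ and $\varphi|_\K$ determine $\K^-$. Therefore
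$$\EE[H(x)^2]=\EE[H(x)M(x)]=\EE[H(x)\varphi(x)]=\EE[H(x)N(x)].$$
Moreover $v(x)\le\EE[M(x)^2]\le G(x,x)$.
\end{proof}

\section{Upper bounds for the one-arm probability}\label{sec-upper}

We keep the notation of Definition \ref{def-HN}. Put $R_0=32\kappa+4\ell$, where $\kappa$ is the constant of Lemma \ref{lem-cut}. For $R\ge R_0$ and $B(o,3R/4)\subset U$, define
$$I(o,R)=\sum_{x,y\in B(o,R/32)}G(x,y)\Gamma(x,y).$$
This is the expected Green energy of $N$ near $o$.

\subsection{The Green energy of the explored field}

\begin{pro}\label{pro-I}
Let $R\ge R_0$ and $B(o,3R/4)\subset U$. Assume that $\EE|N(x)|\le m$ for all $x\in B(o,3R/4)$.
\begin{enumerate}
\item If $\nu<2\alpha/3$, there is $\gamma=\gamma(\alpha,\nu)\in(0,1)$ such that
$$I(o,R)\le CR^{2\alpha-2\nu}(mR^{\nu/2})^\gamma.$$
\item If $\nu>2\alpha/3$, then $I(o,R)\le CR^{2\alpha-2\nu}+CmR^\alpha$. If $\nu=2\alpha/3$, the same bound holds with the last term multiplied by $\log R$.
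\end{enumerate}
\end{pro}
\begin{proof}
(1) Since $\alpha-3\nu/2>0$, we can fix $\gamma\in(0,1)$ with $\alpha-2\nu+\gamma\nu/2>0$. Let $s\le R/8$ be dyadic and let $z\in B(o,R/32+s)$. Then $B(z,2s)\subset B(o,R/2)$. Consider
$$\Sigma=\sum_{x\in B(z,2s)}N(x).$$
By hypothesis, $\EE|\Sigma|\le Cms^\alpha$. By Lemma \ref{lem-HN}(1), $\Sigma$ is a conditional expectation of the centered Gaussian variable $\sum_{x\in B(z,2s)}\varphi(x)$. This variable has variance at most $Cs^{2\alpha-\nu}$, by \eqref{eq-sum}. Hence $\|\Sigma\|_q\le Cs^{\alpha-\nu/2}$ for $q=(2-\gamma)/(1-\gamma)$. H\"older's inequality gives
\begin{equation}\label{eq-block}
\sum_{x,y\in B(z,2s)}\Gamma(x,y)=\EE[\Sigma^2]\le(\EE|\Sigma|)^\gamma\|\Sigma\|_q^{2-\gamma}\le Cs^{2\alpha-\nu}(ms^{\nu/2})^\gamma.
\end{equation}

Given $x,y\in B(o,R/32)$, let $s$ be the least dyadic number with $s\ge d(x,y)$. Then $s\le R/8$ and $G(x,y)\le Cs^{-\nu}$. Both points lie in $B(z,2s)$ for every $z\in B(x,s)$, and there are at least $cs^\alpha$ such $z$. Since $\Gamma\ge0$, summing \eqref{eq-block} over $z$ and $s$ yields
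$$I(o,R)\le C\sum_ss^{-\nu}s^{-\alpha}R^\alpha s^{2\alpha-\nu}(ms^{\nu/2})^\gamma=CR^\alpha m^\gamma\sum_ss^{\alpha-2\nu+\gamma\nu/2}.$$
The sum is over dyadic $s\le R/8$. By the choice of $\gamma$ it is comparable to its last term, and (1) follows.

(2) Let $S_0$ consist of the vertices of $\K$ and their neighbors, and put $W=B(o,R/2)$. Neighbors of points of $W$ lie in $B(o,3R/4)$. By \eqref{eq-FKG1} and the bound on the degrees, $\PP(w\in S_0)\le Cm$ for $w\in W$.

Let $x,y\in B(o,R/32)$ and apply Lemma \ref{lem-green} with $S=S_0\cup(X\setminus W)$. The terms with $w\notin W$ add up to at most $\sup_{w\notin W}G(w,y)\le CR^{-\nu}$. Taking expectations and using Lemma \ref{lem-HN}(1), we find
$$\Gamma(x,y)\le CR^{-\nu}+Cm\sum_{w\in W}G(x,w)G(w,y).$$
Multiply by $G(x,y)$ and sum over $x,y$. By \eqref{eq-sum}, the first term contributes at most $CR^{\alpha+\beta-\nu}=CR^{2\alpha-2\nu}$. For the second term, use \eqref{eq-tri} with $r=R$ for each $x$. The dyadic sum there is bounded if $\nu>2\alpha/3$, and is at most $C\log R$ if $\nu=2\alpha/3$.
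\end{proof}

\subsection{The energy inequality and its consequence}

\begin{pro}\label{pro-energy}
If $R\ge R_0$ and $B(o,3R/4)\subset U$, then
$$\sum_{x\in B(o,R/(32\kappa))}v(x)\le CR^{\nu/2}\Big(\max_{B(o,3R/4)}v\Big)^{1/2}I(o,R)^{1/2}.$$
\end{pro}
\begin{proof}
Let $\eta$ be given by Lemma \ref{lem-cut} with $r=R/(32\kappa)$. It is supported in $B(o,R/32)$. Lemma \ref{lem-HN}(4), inequality \eqref{eq-dual} and the Cauchy--Schwarz inequality give
\begin{align*}
\sum_x\eta(x)^2v(x)&=\EE\sum_x(\eta H)(x)\,(\eta N)(x)\\
&\le\big(\EE\,\mathcal E(\eta H,\eta H)\big)^{1/2}\Big(\sum_{x,y}\eta(x)\eta(y)G(x,y)\Gamma(x,y)\Big)^{1/2}.
\end{align*}
The last sum is at most $I(o,R)$, because $\Gamma\ge0$. Next apply Lemma \ref{lem-Cacc} to $H$. Since $\eta$ is deterministic and $\EE[H(x)H(y)]\le\sqrt{v(x)v(y)}$,
$$\EE\,\mathcal E(\eta H,\eta H)\le\mathcal E(\eta,\eta)\max_{B(o,3R/4)}v\le CR^\nu\max_{B(o,3R/4)}v.\qedhere$$
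\end{proof}

For $r\ge1$, set
$$\psi(r)=\begin{cases}r^{-\rho}&\text{if }\nu\ne2\alpha/3,\\ r^{-\rho}(1+\log r)&\text{if }\nu=2\alpha/3.\end{cases}$$
In both cases, $\psi(r')\le C\psi(r)$ whenever $r,r'\ge1$ and $r'\ge r/4$.

\begin{theo}\label{th-upper}
Assume {\em A1--A3}. For every finite set $U\subset X$ and every $x\in U$,
$$\PP(\Cl(x)\not\subset U)\le C\,\EE\big[|\varphi(x)|;\ \Cl(x)\not\subset U\big]\le C'\psi(\delta(x)),$$
where $\delta(x)=\max\{1,d(x,X\setminus U)\}$. In particular, $\theta(x,R)\le C\psi(R)$ for all $x\in X$ and $R\ge1$.
\end{theo}
\begin{proof}
By \eqref{eq-FKG1} and Lemma \ref{lem-HN}(3), it suffices to bound
$$L=\max_{x\in U}\frac{\sqrt{v(x)}}{\psi(\delta(x))}$$
by a constant. We may assume $L>0$. Let the maximum be attained at $o$, and put
$$R=\delta(o),\qquad m=\sqrt{v(o)}=L\psi(R).$$
If $R<R_0$, then $L\le C$ because $v(o)\le G(o,o)$. So assume $R\ge R_0$.

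The ball $B(o,3R/4)$ is contained in $U$, and $\delta\ge R/4$ on it. By the definition of $L$, there is a constant $C_1\ge1$ such that $v\le C_1m^2$ on this ball. Apply Lemma \ref{lem-MV} to $v$, with $r=R/(32\kappa)$ and $\epsilon=1/(2C_1)$. The first term on its right-hand side is at most $m^2/2$. Absorbing it and using Proposition \ref{pro-energy}, we obtain
$$m^2\le CR^{-\alpha}\sum_{x\in B(o,r)}v(x)\le CR^{\nu/2-\alpha}\,m\,I(o,R)^{1/2}.$$
That is,
\begin{equation}\label{eq-close}
m^2\le CR^{\nu-2\alpha}I(o,R).
\end{equation}
By Lemma \ref{lem-HN}(3), $\EE|N|\le Cm$ on $B(o,3R/4)$, so Proposition \ref{pro-I} applies.

If $\nu<2\alpha/3$, then $L=mR^{\nu/2}$ and \eqref{eq-close} gives $L^2\le CL^\gamma$. Hence $L\le C$.

If $\nu\ge2\alpha/3$, then $\rho=\beta$ and \eqref{eq-close} gives $m^2\le CR^{-\nu}+Cm\psi(R)$. Here $R^{-\nu/2}\le\psi(R)$, so $L^2\le C+CL$. Again $L\le C$.

The last assertion is the case $U=B(x,R)$.
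\end{proof}

\section{Lower bounds and cluster volumes}\label{sec-lower}

Fix $o\in X$. By Theorem \ref{th-upper}, $\Cl(o)$ is almost surely finite. So the closure $\K_o$ of the component of $o$ in $\{\varphi\ne0\}$ is compact, and the strong Markov property applies to it. Given $\F_{\K_o}$, the field outside $\K_o$ is centered Gaussian with covariance $G_{\K_o}$.

The first part of the next lemma is Lupu's formula \cite{Lupu}. The third part is an analogue of the tree-graph inequality of Aizenman and Newman \cite{AN}.

\begin{lem}\label{lem-conn}
Let $y,z\in X$, and let $Q\subset X$ be finite and non-empty.
\begin{enumerate}
\item $\displaystyle\PP(y\in\Cl(o))=\frac2\pi\arcsin\frac{G(o,y)}{\sqrt{G(o,o)G(y,y)}}\asymp G(o,y)$.
\item $\displaystyle\PP(\Cl(o)\cap Q\ne\emptyset)\ge c\,\Big(\sum_{w,w'\in Q}G(w,w')\Big)^{-1/2}\sum_{w\in Q}G(o,w)$.
\item $\displaystyle\PP(y,z\in\Cl(o))\le C\,\EE\big[G(y,z)-G_{\K_o}(y,z)\big]\le C'\sum_wG(o,w)G(w,y)G(w,z)$.
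\end{enumerate}
\end{lem}
\begin{proof}
Let $\Phi=\sum_{w\in Q}\varphi(w)$. On the event $\Cl(o)\cap Q=\emptyset$, the conditional law of $\Phi$ given $\F_{\K_o}$ is symmetric. Hence
$$\EE[\sgn\varphi(o)\sgn\Phi]=\EE[\sgn\varphi(o)\sgn\Phi;\ \Cl(o)\cap Q\ne\emptyset]\le\PP(\Cl(o)\cap Q\ne\emptyset),$$
with equality if $Q$ is a single vertex. The left-hand side is $2/\pi$ times the arcsine of the correlation of $\varphi(o)$ and $\Phi$. This proves (1) and (2).

As in Lemma \ref{lem-HN}(1),
$$\EE[\varphi(y)\varphi(z);\ y,z\in\Cl(o)]=G(y,z)-\EE G_{\K_o}(y,z).$$
So the first inequality in (3) is \eqref{eq-FKG2}. For the second, apply Lemma \ref{lem-green} with $S$ equal to $\Cl(o)$ together with its neighbors. By (1), $\PP(w\in S)\le CG(o,w)$.
\end{proof}

By A2, there is a constant $A\ge2$ such that the annulus
$$Q(o,R)=B(o,AR)\setminus B(o,R)$$
has at least $cR^\alpha$ vertices for all $R\ge1$.

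\begin{pro}\label{pro-mom}
For $R\ge1$, the variable $Y=|\Cl(o)\cap Q(o,R)|$ satisfies
$$\EE Y\ge cR^\beta,\qquad\EE[Y^2]\le CR^{2\beta+\rho}.$$
\end{pro}
\begin{proof}
Write $Q=Q(o,R)$. The first bound follows from Lemma \ref{lem-conn}(1).

Suppose $\nu\ge2\alpha/3$, so that $\rho=\beta$. By Lemma \ref{lem-conn}(3),
\begin{equation}\label{eq-second}
\EE[Y^2]\le C\sum_wG(o,w)\Big(\sum_{y\in Q}G(w,y)\Big)^2.
\end{equation}
The terms with $w\in B(o,2AR)$ contribute at most $CR^{3\beta}$, by \eqref{eq-sum}. Since $3\nu>\alpha$, the others contribute at most
$$CR^{2\alpha}\sum_{w\notin B(o,2AR)}d(o,w)^{-3\nu}\le CR^{3\beta}.$$

Suppose now $\nu<2\alpha/3$. Let $r_*$ be the least $r\ge1$ with $\Cl(o)\subset B(o,r)$. We claim that
\begin{equation}\label{eq-radius}
\sum_{y,z\in Q}\big(G(y,z)-G_{\K_o}(y,z)\big)\le CR^{2\beta}\min\{r_*,R\}^\nu.
\end{equation}
If $r_*+\ell>R/2$, then $r_*\ge cR$, and the claim follows from $\sum_{y,z\in Q}G(y,z)\le CR^{2\beta+\nu}$. Otherwise, use Lemma \ref{lem-green} with $S=B(o,r_*+\ell)$. Because $G(o,\cdot)$ is superharmonic, the walk from $y\in Q$ hits $S$ with probability at most $G(o,y)/\min_SG(o,\cdot)\le C(r_*/R)^\nu$. Also $G(w,z)\le CR^{-\nu}$ for $w\in S$ and $z\in Q$. This proves \eqref{eq-radius}.

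Theorem \ref{th-upper} gives $\PP(r_*>r)\le Cr^{-\nu/2}$ for $r\ge1$. Hence $\EE[\min\{r_*,R\}^\nu]\le CR^{\nu/2}$. The first inequality of Lemma \ref{lem-conn}(3) now yields $\EE[Y^2]\le CR^{2\beta+\nu/2}$.
\end{proof}

\begin{theo}\label{th-main}
Assume {\em A1--A3}. The following estimates hold for all $o\in X$, $R\ge1$ and $n\ge1$.
\begin{enumerate}
\item If $\nu<2\alpha/3$, then
$$\theta(o,R)\asymp R^{-\nu/2},\qquad\PP(|\Cl(o)|\ge n)\asymp n^{-\nu/(2\alpha-\nu)}.$$
\item If $\nu>2\alpha/3$, then
$$\theta(o,R)\asymp R^{-(\alpha-\nu)},\qquad\PP(|\Cl(o)|\ge n)\asymp n^{-1/2}.$$
\item If $\nu=2\alpha/3$, then $cR^{-\nu/2}\le\theta(o,R)\le CR^{-\nu/2}(1+\log R)$.
\end{enumerate}
\end{theo}
\begin{proof}
The upper bounds on $\theta$ are in Theorem \ref{th-upper}. Proposition \ref{pro-mom} gives the lower bounds:
$$\theta(o,R)\ge\PP(Y>0)\ge(\EE Y)^2/\EE[Y^2]\ge cR^{-\rho}.$$

Now let $\nu\ne2\alpha/3$. In both cases the stated volume exponent is $\rho/(\beta+\rho)$. Lemma \ref{lem-conn}(1) and \eqref{eq-sum} give
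$$\PP(|\Cl(o)|\ge n)\le\theta(o,R)+n^{-1}\EE|\Cl(o)\cap B(o,R)|\le CR^{-\rho}+Cn^{-1}R^\beta.$$
The choice $R=n^{1/(\beta+\rho)}$ proves the upper bound. For the lower bound, choose a constant $b\in(0,1)$ so small that, for all $R\ge1$,
$$\EE[Y;\ Y<bR^{\beta+\rho}]\le bR^{\beta+\rho}\theta(o,R)\le\tfrac12\EE Y.$$
The Cauchy--Schwarz inequality then gives
$$\PP(Y\ge bR^{\beta+\rho})\ge\frac{(\EE Y)^2}{4\,\EE[Y^2]}\ge cR^{-\rho}.$$
Take $R=(n/b)^{1/(\beta+\rho)}$.
\end{proof}

\section{The field with a Dirichlet boundary condition}\label{sec-Dir}

Let $D\subset X$, and let $\varphi^D$ be the free field on $\mathbf X$ that vanishes at the vertices outside $D$. Its covariance at the vertices is the Green function $G^D$ of the walk killed on leaving $D$. Write $\theta^D(x,R)$ for its one-arm probability.

Lupu's isomorphism \cite{Lupu} states that $\varphi^2/2$ has the law of the occupation field of the Brownian loop soup of intensity $1/2$ on $\mathbf X$. Removing the loops that meet $X\setminus D$ gives the corresponding description of $\varphi^D$. The two fields can therefore be coupled so that
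\begin{equation}\label{eq-couple}
|\varphi^D|\le|\varphi|\quad\text{on }\mathbf X.
\end{equation}
In particular, the clusters of $\varphi^D$ are finite.

On $D$ we have $G^D(x,x)\asymp1$. By A1 and superharmonicity, $G^D(x,\cdot)$ takes comparable values at neighboring vertices of $D$. It follows that the proofs of \eqref{eq-FKG1} and of Lemmas \ref{lem-HN} and \ref{lem-conn} apply to $\varphi^D$, for vertices in $D$ and with $G^D$ in place of $G$.

\begin{theo}\label{th-Dir}
Assume {\em A1--A3}. Let $D\subset X$, $x\in D$ and $R\ge4\ell$. Let $\tau$ be the exit time of the walk from $D\cap B(x,R/2)$. Then
$$cR^{\nu/2-\alpha}\sum_{y\in Q(x,R)}G^D(x,y)\le\theta^D(x,R)\le C\psi(R)\,\mathbf P_x(Z_\tau\in D).$$
\end{theo}
\begin{proof}
The lower bound is trivial if $Q(x,R)\cap D$ is empty. Otherwise it is Lemma \ref{lem-conn}(2) for this set, because the double sum there is at most $CR^{2\alpha-\nu}$.

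For the upper bound, construct $H$ from $\varphi^D$ and $U=D\cap B(x,R)$, and let $u=\EE H$. By Lemma \ref{lem-HN}, $u$ is subharmonic on $U$. It vanishes on $\partial U\setminus D$, and $\theta^D(x,R)\le Cu(x)$. Lemma \ref{lem-HN}(3), the coupling \eqref{eq-couple} and Theorem \ref{th-upper} show that, for $y\in D\cap B(x,3R/4)$,
$$2u(y)\le\EE\big[|\varphi(y)|;\ \Cl(y)\not\subset B(x,R)\big]\le C\psi(R).$$
Since $Z_\tau\in B(x,3R/4)$, optional stopping gives $u(x)\le C\psi(R)\mathbf P_x(Z_\tau\in D)$.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{Lattices and groups of polynomial growth}

For $\mathbb Z^d$ with conductances bounded above and below, Delmotte's Gaussian estimates \cite{Del} give A3 with $\nu=d-2$. Items 1--3 of Section \ref{sec-model} follow.

For a Cayley graph with volume growth $r^\alpha$, $\alpha\ge3$, the estimates of Hebisch and Saloff-Coste \cite{HSC} give A3 with $\nu=\alpha-2$. The discrete Heisenberg group has $\alpha=4$, so $\theta(x,R)\asymp R^{-1}$. Its product with $\mathbb Z$ has $\theta(x,R)\asymp R^{-3/2}$. Every group of growth degree at least $7$ has $\theta(x,R)\asymp R^{-2}$.

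\subsection{Fractal graphs}

For the graph distance and under A1, Assumptions A2 and A3 are equivalent to two-sided sub-Gaussian heat kernel bounds with walk dimension $\beta$ \cite{GT}. Every pair with $0<\nu\le\alpha-2$ occurs \cite{Barlow}. In these terms, Theorem \ref{th-main} says that the upper critical dimension is $\alpha=3\beta$. Above it, the one-arm exponent equals the walk dimension.

\subsection{The half-space}

Take $\mathbb Z^d$ with unit weights and the Euclidean distance. Let $D=\{y:y_1\ge1\}$ and $o=(1,0,\dots,0)$. We use the classical estimates (see \cite{LL})
$$G^D(o,y)\asymp y_1|y|^{-d}\quad(y\in D),\qquad\mathbf P_o(Z_\tau\in D)\le C/R,$$
where $\tau$ is as in Theorem \ref{th-Dir}. The first gives $\sum_{y\in Q(o,R)}G^D(o,y)\asymp R$. For $d=3,4,5$ the two bounds of Theorem \ref{th-Dir} therefore agree, and
$$\theta^D(o,R)\asymp R^{-d/2}.$$

For $d\ge7$ the upper bound is $CR^{-3}$. Define $Y$ as in Proposition \ref{pro-mom}, using $\varphi^D$. Then $\EE Y\ge cR$, and \eqref{eq-second} gives
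$$\EE[Y^2]\le CR^4\sum_{0<|w|\le3AR}|w|^{1-d}+CR^{2d}\sum_{|w|>3AR}|w|^{5-3d}\le CR^5.$$
Hence $\theta^D(o,R)\asymp R^{-3}$. This is also the half-space exponent of high-dimensional Bernoulli percolation \cite{CH}.

\section{Summary and remaining questions}

Under A1--A3, the one-arm exponent of the cable free field is $\min\{\nu/2,\alpha-\nu\}$. Both regimes come from the single inequality \eqref{eq-close}. The difference between them lies in the Green energy $I(o,R)$. Our bound on it is dominated by pairs of points at distance of order $R$ when $\nu<2\alpha/3$, and by pairs at bounded distance when $\nu>2\alpha/3$.

On the line $\nu=2\alpha/3$ every scale contributes. There we have found the exponent but not the exact logarithmic correction. With a Dirichlet boundary condition, the upper bound of Theorem \ref{th-Dir} holds in every domain. We have checked that it is sharp only for the half-space in dimensions $d\ne6$. Other domains call for two-sided estimates of the killed Green function.

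\end{document}
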